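\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Ind}{{\rm I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\imp}{\Rightarrow}
\newcommand{\qed}{\hfill$\square$\par\medskip}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\begin{document}

\title{The Zdeborov\'a--Boettcher conjecture fails\\ for random regular graphs of degree three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Zdeborov\'a and Boettcher conjectured that the minimum bisection and the maximum cut of a random $d$-regular graph on $n$ vertices add up to the number of edges, up to $o(n)$, because both should be given by the sign-symmetric M\'ezard--Parisi solution of the diluted spin glass. We disprove this for $d=3$ and $d=4$: for infinitely many $n$, the minimum bisection is below the predicted value by a positive multiple of $n$. The proof goes through the spin glass with a ferromagnetic bias. At the point where the bias begins to lower the ground state energy, we show that the odd part of the cavity solution vanishes and that the ground states are locally the solutions of a $2$-sat formula that is at most critical. This allows us to remove the magnetization without losing the energy gained. Nothing is assumed about replica symmetry breaking.
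\end{abstract}

\section{Introduction and main result}

The cavity solution of spin glasses on sparse random graphs is due to M\'ezard and Parisi \cite{MP}. Panchenko \cite{P1RSB} verified their ansatz for the $1$-RSB Gibbs measures of the diluted $p$-spin models, with one exception. If there is no external field and the smallest overlap is zero, his cavity equations control only the odd moments, and they show that the spin magnetizations are symmetrically distributed. The M\'ezard--Parisi formula for the free energy has since been proved in \cite{OpenAI,PMP} for Poisson-diluted models that admit an interpolation bound.

No such bound is available for graph bisection, and the prediction for it rests on the symmetry just mentioned. When the cavity fields are symmetrically distributed, the cavity equations do not see the signs of the couplings. On a random regular graph, the ferromagnet at zero magnetization, the spin glass and the antiferromagnet should then have the same ground state energy. This led Zdeborov\'a and Boettcher \cite{ZB} to conjecture, with numerical support, that a random $d$-regular graph $G$ on $n$ vertices satisfies
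\begin{equation}
{\rm MinBis}(G)+{\rm MaxCut}(G)=\frac{dn}{2}+o(n)
\label{ZBeq}
\end{equation}
with probability tending to one. Dembo, Montanari and Sen \cite{DMS} proved (\ref{ZBeq}) up to an error $o(\sqrt d)\,n$ as $d\to\infty$. We will show that the exact statement is false.

Give each of $n$ vertices $d$ half-edges and let $G_n$ be the multigraph formed by a uniformly random matching with $\lfloor dn/2\rfloor$ pairs. Put independent signs $J_e$ with mean $\rho\in[-1,1]$ on the edges. An edge $e=\{u,v\}$ is \emph{frustrated} by $\sigma\in\{-1,+1\}^n$ if $\sigma_u\sigma_v\ne J_e$. Let $U(\sigma)$ be the number of frustrated edges, let $M(\sigma)=\sum_v\sigma_v$, and set
\begin{equation}
u_n(\rho)=\frac1n\,\e\min_\sigma U(\sigma),\qquad
w_n(\rho)=\frac1n\,\e\min_{|M(\sigma)|\le1}U(\sigma).
\label{uw}
\end{equation}
Thus $nw_n(1)$ is the expected minimum bisection, $nu_n(-1)$ is the expected number of edges missed by a maximum cut, and $u_n(0)$ is the ground state energy of the $\pm1$ spin glass.

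\begin{theorem}\label{Th1}
Let $d\in\{3,4\}$. The limit $u_0=\lim_n u_n(0)$ exists and
\begin{equation}
\liminf_{n\to\infty}w_n(1)<u_0\le\liminf_{n\to\infty}u_n(-1).
\label{main}
\end{equation}
Consequently, there are $\delta>0$ and an infinite sequence of even $n$ along which a uniformly random simple $d$-regular graph satisfies, with probability tending to one,
$$
{\rm MinBis}(G)+{\rm MaxCut}(G)\le\frac{dn}{2}-\delta n .
$$
\end{theorem}

The new assertion is the strict inequality in (\ref{main}). The other two claims about $u_0$ are standard consequences of interpolation \cite{BGT,Salez}, and we recover them along the way. Our argument gives no numerical value for $\delta$. It also does not show that $w_n(1)$ converges, which is why a subsequence appears. We expect (\ref{ZBeq}) to fail for all $d\ge3$, but one computation, in Section \ref{Sec4}, has a known sign only for $d\le4$.

\medskip\noindent
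\textbf{Why the conjecture fails.} We will see that $w_n(\rho)$ is asymptotically nonincreasing in $\rho$, so it is enough to beat $u_0$ at some $\rho<1$. Without the constraint on $M$, the energy stays at $u_0$ up to a threshold $\rho_c<1$ and then decreases. This is the transition to the ferromagnetic phase studied in the physics literature \cite{KT,CKR}. If it is continuous, then slightly above $\rho_c$ the ground states have energy below $u_0$ and small magnetization. But $\pm1$ couplings produce a positive density of small clusters that can be flipped at no cost, and flipping some of them brings the magnetization to zero.

There are two difficulties in making this rigorous. One has to exclude a jump at $\rho_c$ in a model whose solution is not known. One also has to control the spins that are not determined by the energy, since these could carry a large magnetization even when the energy gain is tiny.

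In the next section, we perturb the model and construct a functional that records the response of the ground state energy at $\rho_c$ to finite modifications of the graph. In Section \ref{Sec3}, we write its cavity equations in algebraic form, and in Section \ref{Sec4} we deduce that its odd part vanishes. Section \ref{Sec5} describes the local structure of the set of ground states, and Section \ref{Sec6} uses it to find a ground state with small magnetization. Theorem \ref{Th1} is proved in Section \ref{Sec7}.

\section{The cavity functional via perturbations}\label{Sec2}

Three standard facts will be used throughout. By Azuma's inequality, each minimum in (\ref{uw}) deviates from its mean by more than $s\sqrt n$ with probability at most $2e^{-s^2/C}$. The graphs $G_n$ and $G_{n+1}$ can be coupled to differ in a bounded number of edges, so $nu_n$ and $nw_n$ have bounded increments in $n$. Finally, $u_n$ is Lipschitz in $\rho$, uniformly in $n$.

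The following observation is in the spirit of the zero temperature interpolation of \cite{BGT}.

\begin{lemma}\label{LemPSD}
Let $V$ be a real function on a finite set $\Sigma$, let $\sigma_1,\ldots,\sigma_k:\Sigma\to\{-1,+1\}$, and for $K>0$ let
$$
\Delta^\pm_{ij}=\min_\Sigma\bigl(V+K\,\Ind(\sigma_i\sigma_j\ne\pm1)\bigr)-\min_\Sigma V .
$$
Then $\Delta^-$, $\Delta^-+\Delta^+$ and $\Delta^--\Delta^+$ are positive semidefinite.
\end{lemma}
\textbf{Proof.} With $\Sigma_s=\{V\le\min V+s\}$,
$$
\Delta^\pm_{ij}=\int_0^K\Ind(\sigma_i=\mp\sigma_j\mbox{ on }\Sigma_s)\,ds .
$$
For fixed $s$, take orthonormal vectors indexed by the $\pm1$-valued functions on $\Sigma_s$, and let $e_i,e_i'$ correspond to $\sigma_i,-\sigma_i$. The integrand for $\Delta^-$ is $e_i\cdot e_j$, and the integrand for $\Delta^-\pm\Delta^+$ is $\frac12(e_i\pm e_i')\cdot(e_j\pm e_j')$. \qed

\begin{lemma}\label{LemMon}
If $\rho<\rho'$ then $u_n(\rho')\le u_n(\rho)+O(n^{-1/2})$ and $w_n(\rho')\le w_n(\rho)+O(n^{-1/2})$.
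\end{lemma}
\textbf{Proof.} At a cost $O(\sqrt n)$, keep only $m=\lfloor dn/2\rfloor-\lceil\sqrt n\rceil$ edges. The derivative in $\rho$ of the expected minimum is $\frac m2\e(\Delta^+_{ij}-\Delta^-_{ij})$. Here $K=1$, $\Sigma$ is the set of all configurations or of the balanced ones, and $V$ is the cost of the first $m-1$ edges. The indices $i,j$ are two distinct half-edges, uniform among the $\ell\ge2\sqrt n$ unmatched ones. The diagonal entries of $\Delta^--\Delta^+$ equal $1$, so by Lemma \ref{LemPSD} its off-diagonal average is at least $-1/(\ell-1)$. Hence the derivative is at most $C\sqrt n$. \qed

Let $u(\rho)=\limsup_nu_n(\rho)$ and, until the limit is shown to exist, let $u_0=u(0)$. The function $u$ is continuous and nonincreasing, $u(1)=0$, and $u_0>0$ by a union bound over $\sigma$, because $d>2$. Therefore
$$
\rho_c=\max\bigl\{\rho\in[0,1]:u(\rho)=u_0\bigr\}<1 .
$$
Fix a sequence $\rho_i\to\rho_c$ in $(\rho_c,1)$. Then $u(\rho_i)<u_0$ and $u(\rho_i)\to u_0$.

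\medskip\noindent
\textbf{The perturbed systems.} A \emph{gadget} $T$ is a rational-valued function $h_T(s,\eta)$ of finitely many inner spins $s$ and $k(T)\ge0$ terminal spins $\eta$. To attach it to a graph with free half-edges, we place its terminals on distinct free half-edges chosen uniformly. Each terminal is identified with the spin of its vertex, and $h_T$ is added to the cost. The disjoint union $T\sqcup T'$ has cost $h_T+h_{T'}$, on disjoint sets of spins. Enumerate all gadgets as $T_1,T_2,\ldots$.

Let $R_i=i+i\sum_{j\le i}k(T_j)$ and let $N_i$ be a large integer. Choose independently and uniformly
$$
n\in\{N_i,\ldots,2N_i-1\},\qquad r\in\{R_i,\ldots,2R_i\},\qquad k_1,\ldots,k_i\in\{0,\ldots,i\}.
$$
The system $S_i$ has $n$ vertices, $m=\lfloor dn/2\rfloor-r$ random edges with signs of mean $\rho_i$, and $k_j$ attached copies of $T_j$ for $j\le i$. Hiding a new term among a random number of similar ones is the idea of the cavity perturbation in \cite{Pspins,P1RSB}. Keeping a random number of free half-edges is taken from \cite{COP}.

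We take $N_i$ so large that all errors below of the form $C_iN_i^{-1/4}$, with $C_i$ independent of $N_i$, tend to zero, and such that
\begin{equation}
u_{2N_i}(\rho_i)\ge u(\rho_i)-1/i,\qquad u_{N_i}(\rho_i)\le u(\rho_i)+1/i .
\label{Ni}
\end{equation}
Arbitrarily large $N_i$ with these properties exist. We will deduce Theorem \ref{Th1} from the following statement, where $M$ is the sum of the spins at the $n$ vertices.

\begin{theorem}\label{Th2}
For every such choice of $(N_i)$,
$$
\limsup_{i\to\infty}\p\bigl(S_i\mbox{ has a minimizer with }|M|\le3\bigr)>0 .
$$
\end{theorem}

\noindent
\textbf{The cavity functional.} Pick $k$ distinct free half-edges of $S_i$ uniformly. Let $c_k(\eta)$ be the increase of the minimal cost when the spins at their vertices are forced to equal $\eta\in\{-1,+1\}^k$. With probability tending to one these vertices are distinct and carry no gadget, and then $0\le c_k\le dk$. Pass to a subsequence along which every $c_k$ converges in distribution, and keep the notation $c_k$ for the limit. Define
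\begin{equation}
\Phi(T)=\e\min_{s,\eta}\bigl(h_T(s,\eta)+c_{k(T)}(\eta)\bigr).
\label{Phi}
\end{equation}
This is the limit of the expected change in the minimal cost of $S_i$ when $T$ is attached.

Until the end of the proof of Theorem \ref{Th2}, we write $\rho=\rho_c$. Let $T_{\rm edge}$ be an edge between two terminals, and let $T_{\rm star}$ be an inner spin joined by edges to $d$ terminals. The edges in both have independent signs of mean $\rho$.

\begin{lemma}\label{LemPhi}
The following properties hold.
\begin{enumerate}
\item[{\rm(a)}] $\Phi(T\sqcup T')=\Phi(T)+\Phi(T')$.
\item[{\rm(b)}] Let $T^\circ$ be obtained from $T$ by turning one terminal into an inner spin and joining it to $d-1$ new terminals, with independent signs of mean $\rho$. Then $\e\Phi(T^\circ)=\Phi(T)+\gamma$, where $\gamma$ depends neither on $T$ nor on the terminal.
\item[{\rm(c)}] $\e\Phi(T_{\rm star})-\frac d2\,\e\Phi(T_{\rm edge})\ge u_0$.
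\item[{\rm(d)}] For each $k$ there is $\eta^*\in\{-1,+1\}^{2k}$ such that, with positive probability, $c_{2k}(\eta^*)=0$ and
$$
c_{2k}(\eta)\ge\#\{j\le k:\eta_{2j-1}\eta_{2j}\ne\eta^*_{2j-1}\eta^*_{2j}\}\quad\mbox{for all }\eta .
$$
\end{enumerate}
\end{lemma}
\textbf{Proof.} Given the counts $(n,m,k_1,\ldots,k_i)$, the edge ends and terminals are placed on the half-edges by a uniformly random injection. Shifting a fixed number of the counts by fixed amounts changes their law by $O(1/i)$ in total variation. Since attaching $T'$ changes the minimum by at most $\max|h_{T'}|$, its expected effect is asymptotically the same whether or not $T$ was attached first. This proves (a).

Write $F(n,m)$ for the expected minimal cost given $n$ and $m$. Attach $T$, and let $v$ be the vertex of the chosen terminal. With probability at least $1-C_i/n$, the other half-edges of $v$ belong to $d-1$ distinct edges. Given the counts, the minimal cost has centered fourth moment at most $C_in^2$ by Azuma's inequality. By H\"older's inequality, conditioning on this event therefore changes its mean by at most $C_in^{-1/4}$. The conditioned system is a system with counts $(n-1,m-d+1)$ to which $T^\circ$ is attached. This gives (b) with $\gamma=\lim_i\e(F(n,m)-F(n-1,m-d+1))$.

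In the same way, attaching $T_{\rm star}$ corresponds to the shift $(n,m)\to(n+1,m+d)$, and attaching $T_{\rm edge}$ to $(n,m)\to(n,m+1)$. Hence
$$
2\,\e\Phi(T_{\rm star})-d\,\e\Phi(T_{\rm edge})=\lim_i\e\bigl(F(n+2,m+d)-F(n,m)\bigr).
$$
This shift preserves $r$, so the average over $n$ telescopes. As $|F(n,m)-nu_n(\rho_i)|\le C_i$, the right hand side is the limit of $2(2u_{2N_i}(\rho_i)-u_{N_i}(\rho_i))$, and (\ref{Ni}) gives (c).

By (\ref{Ni}) and the bounded increments of $nu_n$, the expected fraction of edges frustrated by a uniformly chosen minimizer of $S_i$ is bounded away from zero. By Jensen's inequality, so is the probability that $k$ randomly chosen edges are all frustrated. Remove these edges, which shifts $m$ by $k$, and let $\eta^*$ be the values of the minimizer at their ends. When all $k$ edges are frustrated, minimality says that
$$
c_{2k}(\eta)+k-\#\{j:\eta_{2j-1}\eta_{2j}\ne\eta^*_{2j-1}\eta^*_{2j}\}\ge c_{2k}(\eta^*)+k .
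$$
In particular $c_{2k}(\eta^*)=0$. These conditions are closed and $\eta^*$ takes finitely many values, so (d) follows in the limit. \qed

Property (c) is the Aizenman--Sims--Starr bound \cite{ASS}.

\section{The cavity equations in algebraic form}\label{Sec3}

We will glue gadgets and take formal linear combinations of them, as is done for graphs in \cite{FLS}. A \emph{branch} is a gadget $X(s,\eta)$ with a single inner spin $s$, called the root, considered up to the order of its terminals. Define
\begin{gather*}
(XY)(s,\eta,\eta')=X(s,\eta)+Y(s,\eta'),\qquad X^*(s,\eta)=X(-s,\eta),\\
(LX)(s,\eta)=\min_{s'}\bigl(\Ind(s\ne s')+X(s',\eta)\bigr).
\end{gather*}
The product identifies two roots, and $L$ joins the old root to a new one by a positive edge. The unit $\mathbf 1$ is the zero function with no terminals.

From now on, sums and multiples of branches are formal. They form a commutative real algebra, to which $*$, $L$ and $\Phi$ extend linearly. Write $|X|$ for the sum of the coefficients of $X$. The maps $L$ and $*$ commute, and
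\begin{equation}
L^2=L,\qquad\Phi(X^*)=\Phi(X),\qquad\Phi(X\cdot LY)=\Phi(LX\cdot Y).
\label{rules}
\end{equation}
Let $t(s,\eta)=\Ind(s\ne\eta)$ be a positive edge from the root to one terminal, so that $Lt=t$. Put
$$
a=\frac{t+t^*}{2},\qquad b=\frac{t-t^*}{2},\qquad\chi=a+\rho b .
$$
Then $\chi$ is an edge whose sign has mean $\rho$. We have $a^*=a$ and $b^*=-b$, so $\Phi(a^jb^k)=0$ for odd $k$. Minimizing out inner spins does not change $\Phi$, and two edges in series act as one edge. Therefore, (b) and (c) in Lemma \ref{LemPhi} give
\begin{gather}
\Phi(tY)=\Phi(\chi^{d-1}\cdot LY)-\gamma|Y|\quad\mbox{for all }Y,
\label{cavity}\\
\Phi(\chi^d)-\frac d2\,\Phi(t\chi)\ge u_0 .
\label{ASSeq}
\end{gather}

\begin{lemma}\label{LemRP}
If $|X|=0$ then $\Phi(XX^*)\ge0$. If moreover $\Phi(XX^*)=0$, then $\Phi(XY)=0$ whenever $|Y|=0$.
\end{lemma}
\textbf{Proof.} Write $X=\sum_p\lambda_pX_p$ with branches $X_p$. Let $T$ be the disjoint union of $\ell$ copies of each $X_p$, and apply Lemma \ref{LemPSD} to $V=h_T+c_{k(T)}$ and the roots. If $K$ exceeds the oscillation of every $X_p$, the penalty in $\Delta^-$ forces two distinct roots to be opposite. By Lemma \ref{LemPhi}(a), the corresponding entry then has mean $\Phi(X_pX_q^*)-\Phi(X_p)-\Phi(X_q)$. Evaluate the quadratic form with weight $\lambda_p/\ell$ on each copy of $X_p$ and let $\ell\to\infty$. Since $\sum_p\lambda_p=0$, we get the first claim. The second is the Cauchy--Schwarz inequality. \qed

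Call $\mu$ a \emph{trial} if it is a convex combination of branches and $\mu=\mu^*=L\mu$. For example, $a$ is a trial. For any $\mu$ with $|\mu|=1$, let
$$
\PP(\mu)=\Phi(\mu^d)-\frac d2\,\Phi(\mu^2).
$$
The next lemma is a form of the replica bound of \cite{FLT}, proved with the random walk interpolation of \cite{Salez}.

\begin{lemma}\label{LemGuerra}
Every trial satisfies $\PP(\mu)\le\liminf_nu_n(0)$.
\end{lemma}
\textbf{Proof.} Take $n$ inner spins with $d$ half-edges each. On uniformly chosen distinct half-edges, place $m$ edges with uniform signs and the roots of $j$ independent branches drawn from $\mu$. Call this gadget $W$, and let $f(m,j)=\e\Phi(W)$. The increments of $f$ are bounded, and Lemma \ref{LemPhi}(a) gives $f(0,dn)=n\Phi(\mu^d)$. Also $f(\lfloor dn/2\rfloor,0)=nu_n(0)$.

Suppose that $W$ has $\ell=dn-2m-j\ge2$ free half-edges. Let $T$ be the disjoint union of $W$ and $\ell$ independent branches from $\mu$. Consider $\frac12(\Delta^-+\Delta^+)$ for $V=h_T+c_{k(T)}$ and $K=1$. By Lemma \ref{LemPhi}(a) and $\mu=\mu^*=L\mu$, its mean entry is
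$$
\begin{array}{ll}
f(m+1,j)-f(m,j)&\mbox{for two distinct free half-edges,}\\
f(m,j+1)-f(m,j)-\Phi(\mu)&\mbox{for a free half-edge and a new root,}\\
\Phi(\mu^2)-2\Phi(\mu)&\mbox{for two distinct new roots.}
\end{array}
$$
All entries lie in $[0,1]$. Lemma \ref{LemPSD}, with weights $1/\ell$ on the half-edges and $-1/\ell$ on the roots, gives
$$
f(m,j+1)\le\frac{f(m,j)+f(m+1,j)}{2}+\frac{\Phi(\mu^2)}{2}+\frac1\ell .
$$
Start from $(0,dn-\lceil n^{2/3}\rceil)$. At each step decrease $j$ by one and, with probability $1/2$, increase $m$ by one. The number of free half-edges performs a simple random walk. Stop when $j=0$ or when this walk leaves $[n^{2/3}/2,2n^{2/3}]$; the latter has probability $o(1)$. Summing the inequality along the path, we get $n\Phi(\mu^d)\le nu_n(0)+\frac{dn}{2}\Phi(\mu^2)+o(n)$. \qed

\section{The odd part vanishes at the threshold}\label{Sec4}

Although $\Phi$ was constructed from the ferromagnetic side of $\rho_c$, it retains no trace of the bias.

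\begin{theorem}\label{ThOdd}
We have $\lim_nu_n(0)=u_0=\PP(a)$, and $\Phi(bY)=0$ for every $Y$.
\end{theorem}
\textbf{Proof.} The cavity equation (\ref{cavity}) with $Y=b$ reads $\Phi(b^2)=\Phi(\chi^{d-1}b)$, that is,
\begin{equation}
\Phi(b^2)=
\begin{cases}
2\rho\,\Phi(ab^2),&d=3,\\
3\rho\,\Phi(a^2b^2)+\rho^3\Phi(b^4),&d=4.
\end{cases}
\label{odd}
\end{equation}
Expand $\chi^d$ in (\ref{ASSeq}), use $\Phi(t\chi)=\Phi(a^2)+\rho\Phi(b^2)$, and substitute (\ref{odd}). The terms quadratic in $b$ cancel, leaving
\begin{equation}
u_0\le\PP(a)\quad(d=3),\qquad u_0\le\PP(a)-\rho^4\Phi(b^4)\quad(d=4).
\label{Euler}
\end{equation}
Lemma \ref{LemRP} gives $\Phi(b^4)\ge0$, and Lemma \ref{LemGuerra} gives $\PP(a)\le\liminf_nu_n(0)\le u_0$. This proves the first claim. It also shows that $a$ maximizes $\PP$ among trials, and that $\rho^4\Phi(b^4)=0$ when $d=4$.

We now show that $\Phi(b^2)=0$. If $\rho=0$ this is (\ref{odd}), so assume $\rho>0$. Let $H(s)=\Ind(s=-1)$ be a unit field at the root and let $Z=\frac12(H+H^*)-\mathbf 1$. Then $Z=Z^*=LZ$ and $|Z|=0$. We claim that
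\begin{equation}
\Phi(b^2Z)=0 .
\label{b2Z}
\end{equation}
For $d=4$, this follows from $\Phi(b^4)=0$ and Lemma \ref{LemRP}. For $d=3$, put $X=L(a^2)-a$. Then $a+sX$ is a trial for $s\in[0,1]$, so by (\ref{rules})
$$
0\ge\frac{d}{ds}\PP(a+sX)\Big|_{s=0}=3\Phi(a^2X)-3\Phi(aX)=3\Phi(XX^*).
$$
Lemma \ref{LemRP} now gives $\Phi(XZ)=0$, that is, $\Phi(a^2Z)=\Phi(aZ)$. On the other hand, (\ref{cavity}) with $Y=Z$ gives $\Phi(aZ)=\Phi(a^2Z)+\rho^2\Phi(b^2Z)$. This proves (\ref{b2Z}).

Two more identities are needed. The branch $HH^*$ is constant, so $\Phi(b^2HH^*)=\Phi(b^2)$. Next, if the root has two edges and the field $H^2$, then $s=+1$ is always optimal. Such a gadget is thus a disjoint union of two one-terminal gadgets, each depending on only one of the two signs. By Lemma \ref{LemPhi}(a), $\Phi(b^2H^2)=0$, and likewise for $H^*$. Expanding $Z^2$ and using these identities with (\ref{b2Z}), we find
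$$
\Phi(b^2Z^2)=\tfrac12\Phi(b^2)-2\Phi(b^2)+\Phi(b^2)=-\tfrac12\Phi(b^2).
$$
Lemma \ref{LemRP}, applied to $bZ$ and to $b$, says that $\Phi(b^2Z^2)\le0$ and $\Phi(b^2)\le0$. Hence $\Phi(bb^*)=-\Phi(b^2)=0$. It follows that $\Phi(bY)=0$ whenever $|Y|=0$, and then for all $Y$ because $\Phi(b)=0$. \qed

For $d\ge5$ the quadratic terms still cancel, but the remainder in (\ref{Euler}) is no longer a single square, and we do not know its sign.

\section{Local structure of the ground states}\label{Sec5}

Let $\GG(T)$ be the random set of minimizers in (\ref{Phi}). If $f$ is a rational-valued function of the spins of $T$, write $T[f]$ for the gadget with cost $h_T+f$. By bounded convergence, as $\kappa\downarrow0$ through the rationals,
\begin{equation}
\frac{\Phi(T[\kappa f])-\Phi(T)}{\kappa}\longrightarrow\e\min_{\GG(T)}f .
\label{deriv}
\end{equation}

\begin{lemma}\label{LemTies}
Almost surely, $\GG(T\sqcup T')$ is the product of its projections onto the spins of $T$ and of $T'$. If a terminal of $T$ enters $h_T$ only through one edge to an inner spin, then the law of the projection of $\GG(T)$ onto the inner spins does not depend on the sign of that edge.
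\end{lemma}
\textbf{Proof.} Let $f$ and $f'$ be functions of the spins of $T$ and $T'$ respectively. By Lemma \ref{LemPhi}(a) and (\ref{deriv}), the nonnegative variable $\min(f+f')-\min f-\min f'$, with minima over $\GG(T\sqcup T')$, has mean zero. Taking $-f$ and $-f'$ to be indicators of single configurations proves the first claim.

By Theorem \ref{ThOdd}, $\Phi(tY)=\Phi(t^*Y)$ for every branch $Y$. So if $f$ depends only on the inner spins, the limit in (\ref{deriv}) does not depend on the sign. For $f=\Ind_B$, this limit is the probability that the projection is contained in $B$, and these probabilities determine its law. \qed

Let $\TT$ be the $d$-regular tree with root $o$. Pick a uniform vertex of $S_i$. With probability tending to one, its neighborhood of any fixed radius is a tree containing no free half-edges or gadgets. We identify it with a ball in $\TT$ by a uniformly random rooted isomorphism. For a finite subtree $A$ and $s\in\{-1,+1\}^A$, let $C_A(s)$ be the increase of the minimal cost when the spins in $A$ are forced to equal $s$.

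Let $T_A$ be the gadget whose inner spins are $A$, whose terminals are the outer neighbors of $A$, and whose cost is the number of frustrated edges meeting $A$. Deleting $A$ only shifts the counts of $S_i$, as in the proof of Lemma \ref{LemPhi}. Hence $(J,(C_A)_A)$ converges in distribution. In the limit the signs are independent with mean $\rho$ and, jointly with the signs in $T_A$, the function $C_A$ is distributed as
\begin{equation}
s\mapsto\min_\eta\bigl(h_{T_A}(s,\eta)+c(\eta)\bigr)-\min_{s',\eta}\bigl(h_{T_A}(s',\eta)+c(\eta)\bigr),
\label{CA}
\end{equation}
where $c=c_{k(T_A)}$ is independent of these signs. The limit law is invariant under the automorphisms of $\TT$, so the mass transport principle applies to it \cite{AL}.

The sets $\GG_A=\{C_A=0\}$ are consistent. They are the projections of a closed set $\GG\subseteq\{-1,+1\}^\TT$. By (\ref{CA}),
\begin{equation}
\begin{array}{c}
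\mbox{if two elements of $\GG$ differ only on a finite set, then they frustrate}\\
\mbox{the same number of the edges meeting that set.}
\end{array}
\label{equal}
\end{equation}
Call a vertex $v$ \emph{soft} if both values of $\sigma_v$ occur in $\GG$. A \emph{literal} is a statement $\sigma_v=s$ with $v$ soft, written $(v,s)$. For literals $\alpha,\beta$, write $\alpha\imp\beta$ if every element of $\GG$ that satisfies $\alpha$ also satisfies $\beta$.

Finally, define $x\in\{-1,+1\}^\TT$ by taking $x_o$ to be an independent uniform sign and requiring $x_ux_v=J_{uv}$ on edges. Then $\e x_ux_v=\rho^{{\rm dist}(u,v)}$ for all $u,v$. By a \emph{core} we mean a single vertex if $d=4$ and a pair of adjacent vertices if $d=3$. In both cases a core has four outer neighbors.

\begin{theorem}\label{ThStruct}
The set $\GG$ has the following properties.
\begin{enumerate}
\item[{\rm(i)}] The set $x\GG=\{(x_v\sigma_v)_v:\sigma\in\GG\}$ is independent of $x$.
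\item[{\rm(ii)}] Almost surely, if $\sigma,\sigma'\in\GG$ agree at $v$, then replacing $\sigma$ by $\sigma'$ on one component of $\TT\setminus\{v\}$ gives an element of $\GG$.
\item[{\rm(iii)}] For $\ell\ge1$, the expected number of pairs $\alpha\imp\beta$ with $\alpha$ at $o$ and $\beta$ within distance $\ell$ of $o$ is at most $C\ell$.
\item[{\rm(iv)}] Let $A$ consist of a core $B$ and its neighbors. With positive probability, $\GG_A$ consists of exactly the two configurations that are constant on $B$ and equal to $+1$ on $A\setminus B$.
\end{enumerate}
\end{theorem}
\textbf{Proof.} (i) Condition on $x$ on $A$ and its neighbors, and substitute $s_v\to x_vs_v$ for $v\in A$. All edges inside $A$ become positive, and the signs of the edges to the terminals are irrelevant by Lemma \ref{LemTies}. So the conditional law of $x\GG_A$ does not depend on the condition. Now let $A\uparrow\TT$.

(ii) Let $v\in A$ and $s\in\{-1,+1\}$. Fixing $\sigma_v=s$ turns $T_A$ into a disjoint union of $d$ gadgets. If the value $s$ occurs at $v$ in $\GG(T_A)$, the minimizers of this union are the elements of $\GG(T_A)$ with $\sigma_v=s$. By Lemma \ref{LemTies}, they form a product set.

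(iii) We use the second order condition for the maximum of $\PP$ at $a$. It plays the role of the stability against the propagation of small rearrangements considered in \cite{MPR}.

Write $X\approx X'$ if $|X|=|X'|$ and $\Phi((X-X')Y)=\Phi(X-X')|Y|$ for all $Y$. This relation is preserved by linear combinations, by multiplication and by $L$. If $\mu\approx\mu'$ and $|\mu|=1$, then $\Phi(\mu^k)-\Phi(\mu'^k)=k\Phi(\mu-\mu')$, so $\PP(\mu)=\PP(\mu')$. By (\ref{cavity}) and Theorem \ref{ThOdd},
\begin{equation}
L(a^{d-1})\approx a .
\label{fixed}
\end{equation}
For rational $\kappa>0$, let $H_\kappa(s)=\kappa\Ind(s=-1)$ and $Q=\frac12(H_\kappa+H_\kappa^*)$. Define
$$
X_0=L\bigl(a^{d-1}(Q-\mathbf 1)\bigr),\qquad X_{j+1}=(d-1)L(a^{d-2}X_j),\qquad X=\sum_{0\le j<\ell}X_j .
$$
By (\ref{fixed}), $X_j\approx(d-1)^j(\nu_j-a)$, where $\nu_0=L(a^{d-1}Q)$ and $\nu_{j+1}=L(a^{d-2}\nu_j)$ are trials. For small $s>0$, the element $a+sX$ is therefore equivalent to a trial, and $\PP(a+sX)\le\PP(a)$. The term linear in $s$ vanishes by (\ref{fixed}), and the quadratic term gives
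$$
(d-1)\Phi(a^{d-2}X^2)\le\Phi(X^2).
$$
By (\ref{rules}), $(d-1)\Phi(a^{d-2}X_jX_k)=\Phi(X_{j+1}X_k)=\Phi(X_jX_{k+1})$. Thus $\Phi(X_jX_k)=m_{j+k}$ depends only on $j+k$, and the last inequality telescopes to
\begin{equation}
\sum_{\ell\le j<2\ell}m_j\le\sum_{0\le j<\ell}m_j .
\label{doubling}
\end{equation}

The number $(d-1)^{-j}m_j$ is the mixed second difference of $\Phi$ for a path with $j+1$ edges, with respect to two fields of size $\kappa$ and random direction at its ends $o$ and $v$. By (\ref{deriv}) and the proof of (i), after division by $\kappa$ it converges as $\kappa\downarrow0$ to
$$
\frac14\sum_{g,g'=\pm1}\e\Bigl(\min_\GG\bigl(\Ind(\sigma_o\ne g)+\Ind(\sigma_v\ne g')\bigr)-\min_\GG\Ind(\sigma_o\ne g)-\min_\GG\Ind(\sigma_v\ne g')\Bigr).
$$
The expression inside the expectation is $1$ if $o,v$ are soft and $(o,g)\imp(v,-g')$, and is $0$ otherwise. Hence $4d\,m_j/\kappa$ tends to the expected number $q_j$ of pairs $\alpha\imp\beta$ with $\alpha$ at $o$ and $\beta$ at distance $j+1$. By (\ref{doubling}), $\sum_{j<\ell}q_j\le\ell q_0$ when $\ell$ is a power of two, which proves (iii).

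(iv) Name the neighbors of $B$ as $v_1,v_1',v_2,v_2'$, with $v_j$ and $v_j'$ adjacent to the same vertex of $B$. Pair the $d-1$ terminals at $v_j$ with those at $v_j'$, and consider the event in Lemma \ref{LemPhi}(d) for these $2(d-1)$ pairs. On this event, changing one coordinate of $\eta^*$ makes $c$ positive. The set $\{c=0\}$ is a product over the terminals, by Lemma \ref{LemTies} applied to gadgets with zero cost. So it equals $\{\eta^*\}$.

Give the edges to the terminals the signs $\eta^*$. Make the two edges from $B$ to $v_1',v_2'$ negative and the other edges inside $A$ positive. These signs occur with positive probability, since $0\le\rho<1$. With $\eta=\eta^*$, both configurations in the statement have $h_{T_A}+c=2$.

For an arbitrary configuration, if the spins at $v_j$ and $v_j'$ agree, then one of their two edges to $B$ is frustrated. If they disagree, each of their $d-1\ge2$ pairs of terminals contributes at least $1$, through a frustrated edge or through the lower bound on $c$. Hence $h_{T_A}+c\ge2$. Equality forces $c(\eta)=0$ and no frustration inside $B$ or on the edges to the terminals. This leaves only the two stated configurations. \qed

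\section{A ground state with small magnetization}\label{Sec6}

By Theorem \ref{ThStruct}(ii), a configuration lies in $\GG$ as soon as its restriction to every edge occurs in $\GG$. Indeed, we can match it on larger and larger subtrees by gluing one edge at a time, and $\GG$ is closed. Thus $\GG$ is the set of solutions of a $2$-sat formula. The \emph{cone} of a literal $\alpha$ is $K(\alpha)=\{\beta:\alpha\imp\beta\}$.

\begin{lemma}\label{LemCones}
Almost surely, the following hold.
\begin{enumerate}
\item[{\rm(1)}] If $\alpha\imp\beta$ and $u$ is on the path between their vertices, then $\alpha\imp\lambda\imp\beta$ for some literal $\lambda$ at $u$. In particular, cones are connected.
\item[{\rm(2)}] Any two literals $\lambda$ with $\alpha\imp\lambda\imp\beta$ are comparable under $\imp$.
\item[{\rm(3)}] If $\sigma\in\GG$ is changed on the vertices of $K(\alpha)$ so as to satisfy all literals in $K(\alpha)$, then it remains in $\GG$.
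\end{enumerate}
\end{lemma}
\textbf{Proof.} (1) We may assume that $u$ is interior to the path. Take $\sigma\in\GG$ violating $\beta$, and let $\lambda=(u,-\sigma_u)$. An element satisfying $\alpha$ and an element violating $\beta$ never agree at $u$, since otherwise we could glue them there. So $u$ is soft, every element satisfying $\alpha$ satisfies $\lambda$, and every element violating $\beta$ violates $\lambda$.

(2) Let $u$ be the vertex on the path from $\alpha$ to $\beta$ that is nearest to $\lambda$. By (1), $\alpha\imp\lambda_1\imp\lambda\imp\lambda_2\imp\beta$ with $\lambda_1,\lambda_2$ at $u$, which forces $\lambda_1=\lambda_2$. So $\lambda$ is equivalent to the unique literal at $u$ implied by $\alpha$. By (1) again, these literals imply one another in order along the path.

(3) Only edges $\{u,v\}$ with $u$ in the cone and $v$ outside it need checking. Either $v$ is not soft, or $\alpha$ does not determine its value. In both cases some element of $\GG$ satisfies $\alpha$ and agrees with $\sigma$ at $v$, and it has the required restriction to the edge. \qed

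We now choose between the two literals at a vertex by comparing their cones, a variant of the usual ordering rule for $2$-sat \cite{APT}. Give the pairs $(v,s)$ independent weights $\xi_{v,s}$, uniform on $[1,2]$, and let $W(\alpha)\in[1,\infty]$ be the total weight of $K(\alpha)$. Let $D$ be the set of soft vertices at which both cones are infinite. Define $\tau_v$ as follows:
\begin{itemize}
\item if $v$ is not soft, $\tau_v$ is its only value in $\GG$;
\item if $v$ is soft and $v\notin D$, $\tau_v$ is the almost surely unique sign $s$ with $W(v,s)<W(v,-s)$;
\item if $v\in D$, then $\tau_v=0$.
\end{itemize}
For soft $v\notin D$, the cone $K(v,\tau_v)$ is finite and all its literals agree with $\tau$. Indeed, if $(v,\tau_v)\imp(u,s)$, then
\begin{equation}
W(u,s)\le W(v,\tau_v)<W(v,-\tau_v)\le W(u,-s).
\label{order}
\end{equation}

Next we transfer this rule to the finite systems, whose vertices are also given independent weights. The variable $\tau_o$ is an $L^1$ limit of continuous $[-1,1]$-valued functions of the marks $(J,C,\xi)$ in finite balls, which can be taken invariant under the automorphisms of the ball. Apply such a function at every vertex of $S_i$, using the value $0$ where the ball is not a full tree. If the approximation improves slowly enough with $i$, we obtain marks $\tau^i$ that converge to $\tau$ jointly with $(J,C,\xi)$.

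Among the minimizers of $S_i$, let $\sigma^i$ be one that maximizes $\sum_v\tau^i_v\sigma_v$. Let $\zeta^i=\pm1$ be such that $\zeta^iM(\sigma^i)=|M(\sigma^i)|$. Pass to a further subsequence along which all the marks converge jointly, and denote the new limits by $\sigma$ and $\zeta$. The joint law is again invariant under automorphisms, which leave $\zeta$ fixed. Clearly $\sigma\in\GG$.

\begin{theorem}\label{ThMag}
Almost surely $\sigma=\tau$ outside $D$. Moreover, $\e\bigl(|M(\sigma^i)|/n\bigr)\to0$.
\end{theorem}
\textbf{Proof.} Away from the gadgets, no modification of $\sigma^i$ preserves the number of frustrated edges and increases $\sum_v\tau^i_v\sigma_v$. The existence of such a modification inside a given ball is an open condition on the marks, so almost surely $\sigma$ admits no finite one. Suppose that $\sigma_v\ne\tau_v$ for some $v\notin D$. Then $v$ is soft, and imposing the finite cone $K(v,\tau_v)$ is such a modification, by Lemma \ref{LemCones}(3), (\ref{equal}) and (\ref{order}). This proves the first claim, and it follows that
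$$
\e\frac{|M(\sigma^i)|}{n}\longrightarrow\e\,\zeta\sigma_o=\e\,\zeta\tau_o+\e\,\zeta\sigma_o\Ind(o\in D).
$$

The configuration $x\tau$ is given by the same rule applied to $x\GG$ and the weights $\xi_{v,x_vs}$. By Theorem \ref{ThStruct}(i), it is independent of $x$, so $|\e\tau_u\tau_v|\le\rho^{{\rm dist}(u,v)}$. By invariance, in $\e\zeta\tau_o$ we may replace $\tau_o$ by the average of $\tau$ over a long path. This average tends to zero in $L^2$, so $\e\zeta\tau_o=0$.

For the second term we will cover $D$ by long chains of implications. Fix $\ell\ge1$. For a pair $\pi=(\alpha,\beta)$ with $\alpha\imp\beta$, let $I_\pi$ be the set of $v\in D$ that are within distance $\ell$ of both $\alpha$ and $\beta$ and carry a literal $\lambda$ with $\alpha\imp\lambda\imp\beta$. Let $N_v$ be the number of pairs $\pi$ with $v\in I_\pi$. For $v\in D$, each of the two cones at $v$ is infinite and connected, so it has at least $\ell$ literals within distance $\ell$. Taking $\beta$ from one cone and the negation of $\alpha$ from the other shows that $N_v\ge\ell^2$.

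Put $\Omega_\pi=\sum_{v\in I_\pi}1/N_v$, and let $\Pi$ be the set of pairs $\pi$ with $\alpha$ at $o$ and $I_\pi\ne\emptyset$. By Theorem \ref{ThStruct}(iii), $\e\#\Pi\le C\ell$. Mass transport from $v\in I_\pi$ to the vertex of $\alpha$ gives
\begin{equation}
\e\,\zeta\sigma_o\Ind(o\in D)=\e\,\zeta\sum_{\pi\in\Pi}\sum_{v\in I_\pi}\frac{\sigma_v}{N_v},
\qquad
\e\sum_{\pi\in\Pi}\Omega_\pi=\p(o\in D)\le1 .
\label{MT}
\end{equation}

Condition on $x\GG$ and index the pairs $\pi$ by the corresponding literals of $x\GG$. Then $\Pi$, $I_\pi$ and $N_v$ are fixed. By Lemma \ref{LemCones}(2), the literals defining $I_\pi$ can be ordered as $(v_1,s_1)\imp(v_2,s_2)\imp\cdots$, where $s_jx_{v_j}$ is fixed by the condition. Every element of $\GG$ violates an initial segment of this chain and satisfies the rest. Hence, however $\sigma$ depends on $x$,
$$
\Bigl|\sum_{v\in I_\pi}\frac{\sigma_v}{N_v}\Bigr|\le3\max_k|Y_k|,\qquad\mbox{where }Y_k=\sum_{j\le k}\frac{s_j}{N_{v_j}} .
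$$
Split the pairs of vertices according to whether their distance exceeds $r$. By Theorem \ref{ThStruct}(i),
$$
\e(Y_k^2\mid x\GG)\le\rho^r\Omega_\pi^2+d^{r+1}\ell^{-2}\Omega_\pi .
$$
Given $\eps>0$, consider the indices at which the cumulative weight $\sum_{j\le k}1/N_{v_j}$ first reaches a positive multiple of $\eps\Omega_\pi$. There are at most $1/\eps$ of them, and every $Y_k$ is within $\eps\Omega_\pi$ of zero or of the value at one of them. Choosing $r$ with $\rho^{r/2}\le\eps^2$, we obtain
$$
\e\bigl(\max_k|Y_k|\bigm|x\GG\bigr)\le2\eps\Omega_\pi+\eps^{-1}\bigl(d^{r+1}\ell^{-2}\Omega_\pi\bigr)^{1/2}\le3\eps\Omega_\pi+C_\eps\ell^{-2}.
$$
Together with (\ref{MT}) and $\e\#\Pi\le C\ell$, this gives $|\e\zeta\sigma_o\Ind(o\in D)|\le9\eps+C_\eps'/\ell$. Let $\ell\to\infty$ and then $\eps\to0$. \qed

\section{Proofs of Theorems \ref{Th2} and \ref{Th1}}\label{Sec7}

\textbf{Proof of Theorem \ref{Th2}.} Fix a core $B$ containing $o$, and let $E$ be the event in Theorem \ref{ThStruct}(iv). On $E$, the cone of a literal in $B$ consists of the literals in $B$ with the same sign. So $\sigma=\tau$ is constant on $B$, and given $\GG$ its value is a fair sign determined by the weights on $B$. The translates of $\tau_o\Ind_E$ that correspond to disjoint cores are therefore orthogonal. Averaging over many of them shows that $\e\zeta\tau_o\Ind_E=0$, that is,
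$$
\p\bigl(E,\ \sigma\equiv\zeta\mbox{ on }B\bigr)=\tfrac12\,\p(E)>0 .
$$
On $E$, exactly two of the four edges leaving $B$ are frustrated, by (\ref{CA}).

Call a core of $S_i$ \emph{useful} if it carries no gadget, its spins in $\sigma^i$ all equal $\zeta^i$, and it has four outgoing edges of which exactly two are frustrated. This is a local condition on discrete marks. So the expected proportion of vertices in useful cores is bounded away from zero. Since the degrees are bounded, there is $\theta>0$ such that, for large $i$ in our subsequence, with probability at least $\theta$ there are $\theta n$ useful cores that are pairwise disjoint and nonadjacent. By Theorem \ref{ThMag}, with probability at least $\theta/2$ we also have $|M(\sigma^i)|\le\theta n$.

Flip these cores one at a time. The cost never changes, and each flip decreases $\zeta^iM$ by $2$ or $4$. We therefore reach a minimizer with $|M|\le3$. \qed

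\noindent
\textbf{Proof of Theorem \ref{Th1}.} The existence of $\lim_nu_n(0)$ is part of Theorem \ref{ThOdd}, and the second inequality in (\ref{main}) follows from Lemma \ref{LemMon}. Suppose that the first one fails. Then, by Lemma \ref{LemMon}, for every $i$,
$$
\liminf_{n\to\infty}w_n(\rho_i)\ge u_0>u(\rho_i)=\limsup_{n\to\infty}u_n(\rho_i).
$$
Removing the gadgets of $S_i$ and completing its matching produces $G_n$, and changes all costs by at most a constant depending only on $i$. A configuration with $|M|\le3$ is at most one flip away from having $|M|\le1$. By concentration, for fixed $i$ the probability that $S_i$ has a minimizer with $|M|\le3$ tends to zero as $N_i\to\infty$. Choosing $N_i$ so large that this probability is below $1/i$ contradicts Theorem \ref{Th2}. This proves (\ref{main}).

Since $nw_n(1)$ has bounded increments, there are $\delta>0$ and infinitely many even $n$ with $w_n(1)\le u_n(-1)-2\delta$. For these $n$, concentration gives
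$$
{\rm MinBis}(G_n)\le\frac{dn}{2}-{\rm MaxCut}(G_n)-\delta n
$$
outside an event of exponentially small probability. The multigraph $G_n$ is simple with probability bounded away from zero, and conditionally on being simple it is uniform. The last assertion follows. \qed

\begin{thebibliography}{99}

\bibitem{ASS} M. Aizenman, R. Sims, S. L. Starr, Extended variational principle for the Sherrington--Kirkpatrick spin-glass model. Phys. Rev. B \textbf{68} (2003), 214403.

\bibitem{AL} D. Aldous, R. Lyons, Processes on unimodular random networks. Electron. J. Probab. \textbf{12} (2007).

\bibitem{APT} B. Aspvall, M. F. Plass, R. E. Tarjan, A linear-time algorithm for testing the truth of certain quantified Boolean formulas. Inform. Process. Lett. \textbf{8} (1979).

\bibitem{BGT} M. Bayati, D. Gamarnik, P. Tetali, Combinatorial approach to the interpolation method and scaling limits in sparse random graphs. Ann. Probab. \textbf{41} (2013).

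\bibitem{CKR} T. Castellani, F. Krzakala, F. Ricci-Tersenghi, Spin glass models with ferromagnetically biased couplings on the Bethe lattice: analytic solutions and numerical simulations. Eur. Phys. J. B \textbf{47} (2005).

\bibitem{COP} A. Coja-Oghlan, W. Perkins, Spin systems on Bethe lattices. Comm. Math. Phys. \textbf{372} (2019).

\bibitem{DMS} A. Dembo, A. Montanari, S. Sen, Extremal cuts of sparse random graphs. Ann. Probab. \textbf{45} (2017).

\bibitem{FLT} S. Franz, M. Leone, F. L. Toninelli, Replica bounds for diluted non-Poissonian spin systems. J. Phys. A \textbf{36} (2003).

\bibitem{FLS} M. Freedman, L. Lov\'asz, A. Schrijver, Reflection positivity, rank connectivity, and homomorphism of graphs. J. Amer. Math. Soc. \textbf{20} (2007).

\bibitem{KT} C. Kwon, D. J. Thouless, Ising spin glass at zero temperature on the Bethe lattice. Phys. Rev. B \textbf{37} (1988).

\bibitem{MP} M. M\'ezard, G. Parisi, The Bethe lattice spin glass revisited. Eur. Phys. J. B \textbf{20} (2001).

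\bibitem{MPR} A. Montanari, G. Parisi, F. Ricci-Tersenghi, Instability of one-step replica-symmetry-broken phase in satisfiability problems. J. Phys. A \textbf{37} (2004).

\bibitem{OpenAI} OpenAI, The M\'ezard--Parisi formula for diluted spin glasses. Preprint, September 2026.

\bibitem{Pspins} D. Panchenko, Spin glass models from the point of view of spin distributions. Ann. Probab. \textbf{41} (2013).

\bibitem{P1RSB} D. Panchenko, Structure of $1$-RSB asymptotic Gibbs measures in the diluted $p$-spin models. arXiv:1308.1944 (2013).

\bibitem{PMP} D. Panchenko, The M\'ezard--Parisi formula. arXiv:2610.39545 (2026).

\bibitem{Salez} J. Salez, The interpolation method for random graphs with prescribed degrees. Combin. Probab. Comput. \textbf{25} (2016).

\bibitem{ZB} L. Zdeborov\'a, S. Boettcher, A conjecture on the maximum cut and bisection width in random regular graphs. J. Stat. Mech. (2010), P02020.

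\end{thebibliography}

\end{document}
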